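\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Real}{\mathrm{Re}\,}

\begin{document}
\title{Point counts and the massless two-point function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition, valid at every loop order, for the Taylor expansion of a massless two-point Feynman integral to be of mixed Tate type. The condition is that a single variety, the complement of the graph hypersurface in the torus, has a polynomial number of points over finite fields, after a finite extension. More precisely, the pure constituents of the Taylor coefficients, regarded as motivic periods, are exactly those which occur in this count. As a corollary, the graphs which evaluate to motivic multiple zeta values to all orders are characterized by finitely many forbidden minors. They have bounded treewidth and can be recognized in linear time.
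\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a connected graph with $n+1$ edges and $h$ loops. Its graph polynomial is $U_\Gamma=\sum_T\prod_{e\notin T}\alpha_e$, where $T$ runs over the spanning trees. Suppose that $\Gamma$ is primitive divergent: it has $2h$ edges, and each non-empty proper subgraph has more than twice as many edges as loops. Cutting the last edge gives a massless two-point graph. We raise its propagators to the powers $1+\e_1,\ldots,1+\e_n$ and work in dimension $4-2\e_0$. Apart from gamma factors and a power of the momentum, its Feynman integral is
\begin{equation}\label{I}
I(\Gamma)=\int_{\alpha_i>0}\alpha_1^{\e_1}\cdots\alpha_n^{\e_n}\,U_\Gamma^{\,\e_0-2}\Big|_{\alpha_{n+1}=1}d\alpha_1\ldots d\alpha_n=\sum_{a}I_a\,\e^a ,
\end{equation}
where $a$ runs over multi-indices. The problem is to tell from $\Gamma$ what kind of numbers the $I_a$ are.

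For the two-loop two-point function they are multiple zeta values, by Bierenbaum and Weinzierl \cite{BW}. Brown \cite{Br1} found a sufficient condition on $U_\Gamma$ for this to happen and applied it up to five loops. His method was carried further in \cite{Br2,Pa}. It gives no information about a graph which violates the condition.

A second approach goes back to Kontsevich, who suggested that multiple zeta values should be reflected in a polynomial number of zeros of $U_\Gamma$ over $\F_q$. The count is polynomial up to 13 edges \cite{St,Sch} but not in general \cite{BB}, and Brown and Schnetz \cite{BS} found $\phi^4$ graphs for which it involves a K3 surface. As they point out \cite[\S1.2]{BS}, there is a priori no way to pass from the count to the integral. The count is an alternating sum, in which cohomology may cancel. An integral, for its part, may see only a small piece of the cohomology. Brown and Doryn \cite{BDo} showed that for one K3 graph the \emph{integrand} at $\e=0$ has a class of Hodge type $(13,11)$ in the cohomology of the hypersurface complement.

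In this paper we show that both difficulties disappear if one counts points in the torus and keeps the whole Taylor expansion. The two approaches then give the same answer for every graph.

\subsection{Results}
Each $I_a$ has a natural lift to a motivic period $I^\mm_a$ (\S\ref{sectTaylor}). The Galois conjugates of a motivic period $\xi$ span a system of realizations $M(\xi)$, which is the smallest one having $\xi$ as a period. We say that $\xi$, or $M(\xi)$, is of \emph{Tate type} if the Hodge numbers $h^{p,q}$ of $M(\xi)$ vanish for $p\ne q$. Motivic multiple zeta values are of Tate type, as are motivic multiple polylogarithms at algebraic points.

For any graph $\Gamma$ with $n+1$ edges, put
$$X_\Gamma=\{\alpha\in\G_m^n:\ U_\Gamma(\alpha_1,\ldots,\alpha_n,1)\neq0\},\qquad N_\Gamma(q)=|X_\Gamma(\F_q)| .$$
For disconnected graphs, $U_\Gamma$ is defined using maximal spanning forests. We call $N_\Gamma$ \emph{potentially polynomial} if there are a number field $F$, an integer $m\geq1$ and a polynomial $P$ such that $N_\Gamma(q)=P(q)$ whenever $\F_q$ is an algebra over $\mathcal O_F[1/m]$. In the following four theorems $\Gamma$ is primitive divergent.

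\begin{thm}\label{thmcrit}
The following are equivalent:
\begin{enumerate}
\item every Taylor coefficient $I^\mm_a$ is of Tate type;
\item $N_\Gamma$ is potentially polynomial;
\item for every minor $\gamma$ of $\Gamma$, all cohomology groups of $X_\gamma$ are of Tate type.
\end{enumerate}
\end{thm}

When the criterion fails, the count says what is needed in place of Tate motives. By Chebotarev's theorem, $N_\Gamma$ determines the virtual Galois representation underlying
$$[X_\Gamma]=\sum_j(-1)^j[H^j(X_\Gamma)] .$$

\begin{thm}\label{thmdict}
Let $S$ be a simple system of realizations, or an irreducible $\ell$-adic Galois representation. A Tate twist of $S$ is a constituent of some $M(I^\mm_a)$ if and only if a Tate twist of $S$ has non-zero coefficient in $[X_\Gamma]$.
\end{thm}

For multiple zeta values one must also control ramification.

\begin{thm}\label{thmram}
(1) If every $I^\mm_a$ is a linear combination of motivic multiple zeta values, then $N_\Gamma(q)$ is given by a polynomial for all $q$ prime to some fixed integer.

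(2) If $N_\Gamma(q)$ is given by one polynomial for all prime powers $q$, then the $\ell$-adic realization of each $M(I^\mm_a)$ is an iterated extension of representations $\Q_\ell(k)$, and is unramified outside $\ell$.
\end{thm}

These results rest on the fact that the single integral \eqref{I} generates all the others attached to $\Gamma$.

\begin{thm}\label{thmgen}
Replace $U_\Gamma^{-2}$ in \eqref{I} by any regular function on $X_\Gamma$, defined over $\Q$, for which the integral converges absolutely at $\e=0$. Then every motivic Taylor coefficient of the new integral is a $\Q$-linear combination of Galois conjugates of the $I^\mm_a$.
\end{thm}

This allows arbitrary numerators and any even dimension. Next, the criterion can be expressed in terms of the topology of the graph.

\begin{cor}\label{corminor}
There is a finite list of graphs with the following property: a primitive divergent graph has all $I^\mm_a$ in the span of the motivic multiple zeta values if and only if it has no minor in the list. The same is true, with another list, for Tate type. Both classes of graphs have bounded treewidth and can be recognized in linear time.
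\end{cor}

Graphs of bounded treewidth are exponential in number, whereas the number of primitive $\phi^4$ graphs grows factorially \cite{Bor}. So almost every such graph has a Taylor coefficient which is not of Tate type.

\begin{cor}\label{corex}
The conclusions of theorem \ref{thmcrit}\,(1) and theorem \ref{thmram}\,(2) hold for all primitive divergent graphs with at most six loops. The eight-loop graph and the planar nine-loop graph of \cite{BS} each have a Taylor coefficient which is not of Tate type.
\end{cor}

\subsection{Discussion}
Our statements concern motivic periods, and two standard conjectures separate them from statements about real numbers. The period conjecture is needed to conclude that a real number is not a multiple zeta value. In the other direction, theorem \ref{thmram}\,(2) gives the properties which are expected to characterize mixed Tate motives over $\Z$. If they do, then the $I_a$ are multiple zeta values by \cite{Br3}. We prove neither conjecture. We also do not bound the order at which a given constituent first appears, nor do we compute the lists in corollary \ref{corminor}.

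In \cite{Br1} one sets $\e_0=\e$ and $\e_i=n_i\e$, with $n_i$ positive integers. As the $n_i$ vary, the resulting coefficients span the same space as the $I^\mm_a$. If one of our criteria fails, it fails for every $(n_i)$ outside a hypersurface.

Our proofs of the equivalence of (1) and (2) in theorem \ref{thmcrit}, and of theorems \ref{thmdict} and \ref{thmgen}, use only condition $(*)$ of \S\ref{secttwist}. They therefore apply to other convergent Euler--Mellin integrals, including massive Feynman integrals in Lee--Pomeransky form \cite{LP} with rational Euclidean kinematics, whenever $(*)$ holds.

Several ingredients come from earlier work. The Mellin transform on a torus is due to Gabber and Loeser \cite{GL}, and its counterpart for differential operators was applied to Feynman integrals in \cite{BBKP}. The role of critical points was emphasized in \cite{LP}. Hodge structures on the completed cohomology of abelian covers are studied in \cite{EH}. Motivic lifts of Taylor coefficients, and the complex integrals which pair a class with a conjugate class, appear for Lauricella functions in \cite{BDu}. Monotonicity under minors is known for the spaces of periods with arbitrary numerators \cite{Br2,Br5}. The main step here is theorem \ref{thmsimple}, which says that the Hodge structure attached to the whole expansion is irreducible up to torsion.

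\subsection{Plan of the paper}
In \S2 we define a module $H$ over a ring of power series, whose periods include the $I_a$. In \S3 we prove that it is irreducible. We compare $H$ with the Taylor coefficients and with minors in \S4, and with point counts in \S5. The corollaries are proved in \S6, and \S7 works out an example.

\section{Parametric integrals as motivic periods}

\subsection{Motivic periods}\label{sectmot}
Let $\cR$ be the Tannakian category of systems of realizations over $\Q$ \cite{De}. An object $M$ consists of a mixed Hodge structure $M_B$ with a real Frobenius, a filtered $\Q$-vector space $M_\dR$, and $\ell$-adic Galois representations, together with comparison isomorphisms. Its ring of motivic periods $\cP$ is spanned by symbols $[M,\gamma,\omega]$, with $\gamma\in M_B^\vee$ and $\omega\in M_\dR$. The de Rham Galois group acts through $\omega$, and $M(\xi)$ is the representation generated by $\xi$; see \cite{Br4}. If one forgets the $\ell$-adic data, everything below remains true except for theorem \ref{thmram} and the statements about Galois representations.

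Call a full subcategory $\cA\subset\cR$ \emph{stable} if it is closed under finite direct sums, subquotients and Tate twists. Then $\cP(\cA)=\{\xi:M(\xi)\in\cA\}$ is a Galois-stable subspace of $\cP$. The objects of Tate type form a stable subcategory. So do the realizations of mixed Tate motives over $\Z$ \cite{DG}, which we denote by $\MT(\Z)$. By \cite{Br3}, the motivic multiple zeta values span the elements of $\cP(\MT(\Z))$ which have weights $\geq0$ and are fixed by the real Frobenius.

\subsection{Twisted cohomology}\label{secttwist}
Let $U\in\Q[\alpha_1,\ldots,\alpha_n]$ be non-zero with non-negative coefficients, and let $X=\G_m^n\setminus\{U=0\}$. In \S3 and \S\ref{sectconj} we assume:
\begin{itemize}
\item[$(*)$] the differences of the exponents of the monomials of $U$ generate $\Z^n$.
\end{itemize}
This holds for a primitive divergent graph. Its edges cannot be split into two parts with additive loop numbers, so any two edges $e,e'$ lie on a common cycle. Hence there are two spanning trees which differ by exchanging $e$ and $e'$.

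Put $f_0=U$ and $f_i=\alpha_i$ for $i\geq1$. The map $f=(f_0,\ldots,f_n)$ is a closed embedding of $X$ into $\G_m^{n+1}$. We write $f^\e=\prod f_i^{\e_i}$.

Let $R=\prod_{j\geq0}\mathrm{Sym}^j(\Q(1)^{n+1})$, a pro-object of $\cR$ with
$$R_\dR=\Q[[\e_0,\ldots,\e_n]],\qquad R_B=\Q[[2\pi i\e_0,\ldots,2\pi i\e_n]].$$
Let $\p$ be its maximal ideal. Let $\cL$ be the pull-back under $f$ of the logarithm sheaf (see \cite{HW}), and $\cL_k=\cL/\p^k\cL$. Concretely, $\cL$ is the free $R$-module of rank one with connection
$$\nabla=d+\sum_i\e_i\,d\log f_i .$$
Its rational flat sections are $f^{-\e}R_B$, and $F^p\cL$ consists of the polynomials in $\e$ of degree at most $-p$. We define $\cL'$ in the same way from the functions $f_i^{-1}$, so that $\cL\otimes_R\cL'=R$.

The $\cL_k$ are symmetric powers of a Kummer extension. Their cohomology groups, with any of the usual supports, are objects of $\cR$, compatibly with cup products and Gysin maps \cite{Sa1,Sa2}. Cohomology with coefficients in $\cL$ means the projective limit over $k$. It is a pro-object of $\cR$ and a finitely generated $R$-module. By a \emph{submodule} we always mean a sub-pro-object which is stable under $R$. Set
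$$H=H^n(X,\cL),\qquad H_c=H^n_c(X,\cL),\qquad H_k=H^n(X,\cL_k),$$
and define $H',H'_c$ using $\cL'$. Since $X$ is affine, $H_k=H/\p^kH$.

Choose a smooth projective compactification $\overline X$ whose boundary $D=\bigcup D_i$ has simple normal crossings, and put
$$\delta_i(\e)=\sum_j\e_j\,\mathrm{ord}_{D_i}(f_j).$$
No $\delta_i$ vanishes identically, since otherwise $f$ would extend across the generic point of $D_i$, whereas $f(X)$ is closed. Near a boundary point, the cohomology of $\cL$ is computed by a Koszul complex on the elements $e^{-2\pi i\delta_i}-1$. So the kernel and cokernel of $H_c\to H$ are killed by a power of $\delta=\prod\delta_i$, and likewise for $\cL'$.

Let $K$ be the fraction field of $R_B$. The cup products $H_c\times H'\to R(-n)$ and $H\times H'_c\to R(-n)$ therefore induce one pairing
\begin{equation}\label{pairing}
\langle\ ,\ \rangle:(H_B\otimes K)\times(H'_B\otimes K)\longrightarrow K ,
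\end{equation}
where we trivialize the twist. It is perfect by Poincar\'e duality.

\subsection{The Taylor coefficients}\label{sectTaylor}
Let $\sigma\subset X(\R)$ be the positive orthant. Choose a smooth projective toric variety whose fan refines the normal fan of the Newton polytope of $U$. Let $Y$ be the complement in it of the closure of $\{U=0\}$. Write $j:X\to Y$ for the inclusion and $B=Y\setminus X$. In every toric chart, $U$ is a monomial times a polynomial with non-negative coefficients and positive constant term. So the closure of $\sigma$ in $Y$ is compact, and its boundary lies in $B$. Integration over $\sigma$, with the positive branch of $f^\e$, gives an $R_B$-linear map
$$\sigma=\sum_a\sigma_a\,(2\pi i\e)^a:\ H^n(Y,j_!\cL)_B\longrightarrow R_B .$$

Call $\omega\in\Omega^n(X)$ \emph{convergent} if $\int_\sigma|\omega|<\infty$. The boundary of $\sigma$ is Zariski dense in $B$, so this means that $\omega$ is regular on $Y$. The de Rham complex of $j_!\cL$ is $\Omega^\bullet_Y(\log B)(-B)\otimes\cL$. Hence a convergent $\omega$ defines a class in $H^n(Y,j_!\cL)_\dR$. For any class $x$ in this space, put
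\begin{equation}\label{Im}
I^\mm_a(x)=\big((2\pi i)^\mm\big)^{|a|}\,[H^n(Y,j_!\cL_{|a|+1}),\sigma_a,x],\qquad I^\mm(x)=\sum_aI^\mm_a(x)\,\e^a .
\end{equation}
The period of $I^\mm(\omega)$ is the Taylor series of $\int_\sigma f^\e\omega$. The map $x\mapsto I^\mm(x)$ is $R_\dR$-linear. Each $I^\mm_a(x)$ has weights $\geq0$, and it is fixed by the real Frobenius because $\sigma$ is real.

For a graph we take $\omega=d\alpha_1\ldots d\alpha_n/U^2$, and this defines $I^\mm_a$. One may take for $Y$ the blow-up of \cite{BEK}, so that $I^\mm_0$ is the usual motivic Feynman period. Passing to a common refinement shows that the choice of fan is immaterial.

Let $V\subset H$ be the image of $H^n(Y,j_!\cL)$. The Koszul argument above applies on $Y$. It shows that the kernel and cokernel of $H^n(Y,j_!\cL)\to H$ are killed by a non-zero homogeneous polynomial $r\in\Q[\e]$. Since $R_B$ has no torsion, $\sigma$ and $I^\mm$ factor through $V$.

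\section{Irreducibility}

Assume $(*)$. The aim of this section is the following result.

\begin{thm}\label{thmsimple}
The module $H$ is torsion-free, and $H/J$ is a torsion module for every non-zero submodule $J\subset H$.
\end{thm}

The Hodge filtration forces a submodule to contain a class which is polynomial in $\e$. The pairing of one such class with the conjugate of another is then an actual function of $\e$, which we can study far from the origin. Write $\mu=d\log\alpha_1\wedge\ldots\wedge d\log\alpha_n$, and let the subscript $\C$ denote completed complexification.

\subsection{Polynomial classes}

\begin{lem}\label{lempoly}
Let $J$ be a non-zero submodule of $H$ or of $H'$. Then $J_\C$ contains the class of $g\mu$ for some non-zero $g\in\mathcal O(X_\C)[\e_0]$.
\end{lem}

\begin{proof}
The two cases differ by the sign of $\e$, so let $J\subset H$. The images $J_k\subset H_k$ of $J$ form a surjective system of mixed Hodge structures. By strictness the $F^pJ_{k,\C}$ also form a surjective system. For a suitable $p$ we obtain a non-zero $x\in J_\C$ whose image in every $H_{k,\C}$ lies in $F^p$.

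The Hodge filtration of $H_k$ is induced by that of the complex $\Omega^\bullet_{\overline X}(\log D)\otimes\cL_k$. For $k>n-p$, the $p$-th step of the latter is the complex $\mathcal K$ with terms
$$\mathcal K^j=\Omega^j_{\overline X}(\log D)\otimes\C[\e]_{\deg\leq j-p},$$
which does not depend on $k$. So the finite-dimensional space $\mathbb H^n(\overline X,\mathcal K)$ maps onto $F^pH_{k,\C}$ for all large $k$. The preimages of $x \bmod \p^k$ form a decreasing sequence of non-empty affine subspaces, which must have a common point. Restricting it to the affine variety $X$, we represent $x$ by $g\mu$ with $g\in\mathcal O(X_\C)[\e_0,\ldots,\e_n]$.

For $1\leq i\leq n$ and any $u\in\mathcal O(X_\C)[\e]$, the form
$$\big(\e_iu+\alpha_i\partial_iu+\e_0\,u\,\alpha_i\partial_i\log U\big)\mu$$
is $\nabla$-exact. Induction on the degree in $\e_1,\ldots,\e_n$ removes these variables from $g$. Finally $g\neq0$, because $x\ne0$.
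\end{proof}

\subsection{An integral formula for the pairing}
Let $\rho$ be the product of the squared norms of the canonical sections of the $\mathcal O(D_i)$, for some smooth metrics. Let $\beta$ be a $2n$-form on $X(\C)$ which is \emph{moderate}: near each point of $D$ it is a smooth form divided by a monomial in the local equations $z_i$ of $D$ and their conjugates.

The integral $\int\rho^w|f|^{2\e}\beta$ converges for $\Real w$ large. Repeated integration by parts in local coordinates continues it meromorphically in $(\e,w)$. Its poles lie on the hyperplanes $w+\delta_i(\e)\in\Z$, and its product with $\prod(w+\delta_i)$ is holomorphic at the origin. As no $\delta_i$ is zero, we may set $w=0$. We denote the resulting meromorphic function of $\e$ by $\int^{\rm reg}|f|^{2\e}\beta$. Its germ at the origin lies in $\delta^{-1}\C[[\e]]$. For a moderate $(2n-1)$-form $\eta$,
$$\int\rho^w\,d(|f|^{2\e}\eta)=-w\int\rho^w|f|^{2\e}\,d\log\rho\wedge\eta ,$$
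so the regularized integral satisfies Stokes' formula.

For $g'=\sum g'_j\e_0^j$ put $g'^*=\sum\overline{g'_j}\,(-\e_0)^j$, and define
$$Z(\e)=\int^{\rm reg}|f|^{2\e}\,g\,g'^*\,\mu\wedge\overline\mu .$$

\begin{lem}\label{lemformula}
Let $x\in H_\C$ and $x'\in H'_\C$ be the classes of $g\mu$ and $g'\mu$. Then $\langle x,\overline{x'}\rangle$ is a non-zero constant times the germ of $Z$ at $\e=0$.
\end{lem}

\begin{proof}
Complex conjugation fixes $2\pi i\e$, and so changes the sign of $\e$. It also fixes the flat section $f^\e$ of $\cL'$. Hence it sends the section $1=f^{-\e}\cdot f^\e$ to $|f|^{2\e}$, and $\overline{x'}$ is represented by $|f|^{2\e}g'^*\overline\mu$.

Let $\mathcal E^\bullet$ be the complex of smooth forms on $\overline X(\C)$, tensored with $\mathcal O(*D)$. By the comparison theorem for each $\cL_k$, the complex $(\mathcal E^\bullet[[\e]],\nabla)$ computes $H_\C$. Its subcomplex of series whose coefficients have compact support in $X$ computes $H_{c,\C}$. Define, coefficient by coefficient,
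$$\Lambda:\mathcal E^n[[\e]]\to\delta^{-1}\C[[\e]],\qquad\Lambda(\xi)=\int^{\rm reg}|f|^{2\e}\,\xi\wedge g'^*\overline\mu .$$
The form $g'^*\overline\mu$ is closed and of type $(0,n)$. Thus $|f|^{2\e}\nabla\eta\wedge g'^*\overline\mu=d(|f|^{2\e}\eta\wedge g'^*\overline\mu)$, and $\Lambda$ kills exact forms. On closed compactly supported forms, $\Lambda$ is the cup product with $\overline{x'}$, up to a constant. Since $\delta^s g\mu$ is cohomologous to such a form for some $s$, the lemma follows.
\end{proof}

\subsection{Stationary phase}

\begin{lem}\label{lemphase}
If $g,g'\in\mathcal O(X_\C)[\e_0]$ are non-zero, then $Z$ is not identically zero.
\end{lem}

\begin{proof}
Let $d,d'$ be the degrees of $g,g'$ in $\e_0$, with leading coefficients $g_d,g'_{d'}$. For $\kappa\in\C^{n+1}$ put $\Phi_\kappa=\sum\kappa_i\log f_i$.

\emph{Step 1: choice of a direction.} A point $c\in X$ is critical for $\Phi_\kappa$ exactly when $\kappa_i=-\kappa_0\,\alpha_i\partial_i\log U(c)$ for $1\leq i\leq n$. So the pairs $(c,\kappa)$ form a variety isomorphic to $X\times\mathbb A^1$, of dimension $n+1$. The projection to $\kappa$ is \'etale precisely at the non-degenerate critical points.

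On $\sigma$, the Hessian of $\log U$ in the variables $\log\alpha_i$ is the covariance matrix of the exponents of $U$, each weighted by the value of its term. It is positive definite by $(*)$. Hence the projection is dominant, and it is finite and \'etale over a dense Zariski open set. Moreover it maps $\sigma\times\R_{>0}$ locally diffeomorphically to $\R^{n+1}$.

We can therefore find a ball in $\R^{n+1}$ over which the critical points are non-degenerate and are given by distinct analytic functions $c_0(\kappa),\ldots,c_s(\kappa)$, with $c_0(\kappa)\in\sigma$. The point $c_0(\kappa)$ sweeps out an open subset of $\sigma$.

The function $\theta_j(\kappa)=\Real\Phi_\kappa(c_j(\kappa))$ has gradient $(\log|f_i(c_j)|)_i$, because $c_j$ is critical. Suppose that $\theta_j$ and $\theta_0$ have the same gradient at some point. Then $|\alpha_i(c_j)|=\alpha_i(c_0)$ for all $i$, and $|U(c_j)|=U(c_0)$. So the triangle inequality for $U(c_j)$ is an equality, and all monomials of $U$ have the same argument at $c_j$. By $(*)$ this gives $c_j=c_0$. Hence $\theta_j-\theta_0$ is not constant for $j\neq0$. We may thus fix a real $\kappa$ such that
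$$\kappa_0\ne0,\qquad \delta_i(\kappa)\neq0\ \text{ for all }i,\qquad\theta_j\neq\theta_0\ \text{ for }j\neq0,\qquad g_d(c_0)\,g'_{d'}(c_0)\neq0 .$$

\emph{Step 2: the boundary.} We study $Z(i\tau\kappa)$ for real $\tau\to\infty$, using a partition of unity on $\overline X(\C)$. Near a point of $D$ we have $\Phi_\kappa=\sum\delta_i(\kappa)\log z_i+\varphi$ with $\varphi$ holomorphic. Replacing the coordinate $z_1$ by $z_1\exp(\varphi/\delta_1(\kappa))$, we may assume that $\varphi=0$. In particular such a chart contains no critical point. Its contribution is a finite sum of powers of $\tau$ times regularized integrals
$$\int\prod_i|z_i|^{2s_i}z_i^{-a_i}\overline z_i^{\,-b_i}\ \psi,\qquad s_i=i\tau\,\delta_i(\kappa),$$
where $\psi$ is smooth, compactly supported and independent of $\tau$. Integrate by parts $k$ times with respect to each $z_i$ and each $\overline z_i$. For large $k$ this leaves a bounded integral, divided by
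$$\prod_i\prod_{u=1}^k(s_i-a_i+u)(s_i-b_i+u).$$
So the contribution decreases faster than any power of $\tau$.

\emph{Step 3: the interior.} What remains is a compactly supported oscillatory integral with phase $2\tau\,\Real\Phi_\kappa$. Its critical points are the $c_j$, and they are non-degenerate. The method of stationary phase gives
$$Z(i\tau\kappa)=\tau^{d+d'-n}\Big(\sum_jA_je^{2i\tau\theta_j}+O(\tau^{-1})\Big),$$
where $A_j$ is a non-zero multiple of $g_d(c_j)\overline{g'_{d'}(c_j)}$. We have $A_0\neq0$, and the frequency $\theta_0$ occurs only once. Hence the sum in brackets does not tend to zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmsimple}]
Let $J\subset H$ and $J'\subset H'$ be non-zero submodules. Since $J'_\C$ is stable under conjugation, the three lemmas show that
\begin{equation}\label{nonorth}
\langle J,J'\rangle\neq0 .
\end{equation}
Taking $g=g'=1$ in lemmas \ref{lemformula} and \ref{lemphase} also shows that $H'\neq0$.

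As \eqref{pairing} is perfect, the torsion of $H$ is the left kernel of $H\times H'_c\to R(-n)$. It is therefore a submodule. It is orthogonal to $H'$, so it vanishes by \eqref{nonorth}.

Now let $J\neq0$. The orthogonal of $J$ in $H'_c$ is a submodule. If $H/J$ were not torsion, the image of this orthogonal in $H'$ would be non-zero, contradicting \eqref{nonorth}.
\end{proof}

\section{Galois conjugates and minors}

\subsection{Conjugates of the Taylor coefficients}\label{sectconj}
Assume $(*)$, and let $\omega$ be a non-zero convergent form. Then $\int_\sigma f^\e\omega$ is not identically zero, by Fourier inversion, so $I^\mm(\omega)\neq0$.

\begin{lem}\label{lemall}
Let $C\subset\cP$ be a Galois-stable subspace. Then
$$J(C)=\{x\in V_\dR:\ I^\mm(x)\in C[[\e]]\}$$
is either $0$ or $V_\dR$.
\end{lem}

\begin{proof}
By \eqref{Im}, $I^\mm_a$ is a morphism of representations from $(V/\p^{|a|+1}V)(-|a|)_\dR$ to $\cP$. So $J(C)$ is the de Rham realization of a sub-pro-object, and it is a submodule because $I^\mm$ is linear over $R_\dR$. The quotient $V_\dR/J(C)$ embeds into $(\cP/C)[[\e]]$, which is torsion-free over $\Q[[\e]]$. If $J(C)\neq0$, this quotient is also a torsion module, by theorem \ref{thmsimple}. Hence it is zero.
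\end{proof}

\begin{proof}[Proof of theorem \ref{thmgen}]
Let $C$ be the span of the conjugates of the $I^\mm_a(\omega)$. Then $J(C)$ contains the non-zero class of $\omega$. So it is all of $V_\dR$, and in particular it contains the class of every convergent form.
\end{proof}

\begin{prop}\label{propcat}
Let $\cA$ be a stable subcategory. Then $I^\mm_a(\omega)\in\cP(\cA)$ for all $a$ if and only if $H_k\in\cA$ for all $k$.
\end{prop}

\begin{proof}
By the Artin--Rees lemma, each $V/\p^kV$ is a subquotient of some $H_{k'}$. This proves sufficiency.

Conversely, suppose that all $I^\mm_a(\omega)$ lie in $\cP(\cA)$. Lemma \ref{lemall} with $C=\cP(\cA)$ shows that $V/\ker I^\mm_a\in\cA$ for every $a$. The same lemma with $C=0$ shows that $\bigcap_a\ker I^\mm_a=0$. Since $V$ is linearly compact, its open subspace $\p^kV$ contains a finite intersection of these kernels. So $V/\p^kV$ is a subquotient of a finite sum of objects of $\cA$, and lies in $\cA$.

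Finally, $rH\subset V$ for the homogeneous polynomial $r$ of \S\ref{sectTaylor}. As $H$ is torsion-free, multiplication by $r$ is an injective morphism $H(\deg r)\to V$. By Artin--Rees again, each $H_k$ is a subquotient of a twist of some $V/\p^{k'}V$.
\end{proof}

\subsection{Contraction and deletion}
For any graph $\Gamma$ with at least one edge, write $H_{\Gamma,k}$ for the object $H_k$ attached to $X_\Gamma$. Setting a different edge variable equal to $1$ transforms $(f_0,\ldots,f_n)$ by an element of $\mathrm{GL}_{n+1}(\Z)$. This amounts to a linear change of the $\e_i$, so $H_{\Gamma,k}$ does not depend on the choice.

\begin{prop}\label{propminor}
If $\gamma$ is a minor of $\Gamma$ with at least one edge, then $H_{\gamma,k}$ is a quotient of a Tate twist of $H_{\Gamma,k}$.
\end{prop}

\begin{proof}
It suffices to remove one edge $e$, and we set some other edge variable equal to $1$. Suppose first that $e$ is not a self-loop, so that $U_\Gamma|_{\alpha_e=0}=U_{\Gamma/e}$. Let $X^+$ be the complement of $U_\Gamma=0$ in $\mathbb A^1\times\G_m^{n-1}$, where $\alpha_e$ is the first coordinate. It is smooth and affine, and $X^+\setminus X_\Gamma=X_{\Gamma/e}$.

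The sheaf $\mathcal N=\cL_k/\e_e\cL_k$ extends to $X^+$, and its restriction to $X_{\Gamma/e}$ is the sheaf $\cL_k$ of that variety. Consider the maps
$$H_{\Gamma,k}\longrightarrow H^n(X_\Gamma,\mathcal N)\xrightarrow{\ \mathrm{Res}\ }H_{\Gamma/e,k}(-1).$$
Both are surjective, since $X_\Gamma$ and $X^+$ have no cohomology in degree $n+1$.

If $e$ is not a bridge, replace $\alpha_e$ and $U_\Gamma$ by $1/\alpha_e$ and $U_\Gamma/\alpha_e$. The same argument then applies to $\Gamma\setminus e$. For a self-loop or a bridge, deletion and contraction give the same polynomial, so every case is covered.
\end{proof}

\section{Counting points}

\subsection{Absence of cancellation}
Condition $(*)$ is not needed in this subsection. A \emph{constituent} may be understood in any one of three senses: a Jordan--H\"older factor in $\cR$, a Jordan--H\"older factor of the $\ell$-adic realization, or a Hodge type $(p,q)$. In each case the Tate twists of a constituent are pairwise distinct. Let $L$ be the class of $\Q(-1)$.

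If $M$ is a finitely generated $R$-module in the category of pro-objects, then $\p^kM/\p^{k+1}M$ is a quotient of a sum of copies of $(M/\p M)(k)$. So $M$ has a well-defined class $[M]$, in which the twists of each constituent contribute an element of $\Z((L^{-1}))$.

\begin{prop}\label{propeuler}
We have
\begin{equation}\label{euler}
[X]=(-1)^n(1-L^{-1})^{n+1}\,[H].
\end{equation}
Up to Tate twists, the following sets coincide: the constituents with non-zero coefficient in $[X]$, the constituents of the groups $H^j(X)$, and the constituents of the $H_k$.
\end{prop}

\begin{proof}
We use the theorem of Gabber and Loeser \cite[Theorem 3.4.1]{GL}, in the form given in \cite[Theorem 3.2]{LMW}. It states that a perverse sheaf on a complex torus $T$, tensored with the tautological local system of $\Q[\pi_1T]$-modules, has cohomology only in degree $0$. Apply this to $f_*\Q_X[n]$ and extend scalars to $R_B$, which is flat over the group ring. We find that $H^j(X,\cL)=0$ for $j\neq n$.

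Put $\cL^{(i)}=\cL/(\e_0,\ldots,\e_{i-1})\cL$, so that $\cL^{(0)}=\cL$ and $\cL^{(n+1)}=\Q$. Multiplication by $\e_i$ gives exact sequences
$$0\longrightarrow\cL^{(i)}(1)\longrightarrow\cL^{(i)}\longrightarrow\cL^{(i+1)}\longrightarrow0 .$$
Their long exact sequences yield \eqref{euler}. They also show that every constituent of $H^j(X)$ is a twist of a constituent of $H$. Now suppose that $S$ occurs in $H$. Its twists contribute a non-zero Laurent series to $[H]$. Since $\Z((L^{-1}))$ is a domain, they contribute a non-zero series to $[X]$ as well. The remaining inclusion is obvious.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmdict}]
The objects which have no twist of $S$ as a constituent form a stable subcategory. Apply propositions \ref{propcat} and \ref{propeuler}.
\end{proof}

\subsection{Polynomial counts}
Katz's theorem \cite{Ka} states that if the count of $X$ is potentially polynomial, equal to $P(q)$, then the Hodge--Deligne polynomial of $X$ is $P(uv)$. We need a converse. The argument is in the spirit of \cite{KW}.

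\begin{lem}\label{lemcount}
Let $X$ be a smooth variety over $\Q$ whose cohomology is of Tate type. Then its count is potentially polynomial, and the polynomial has integer coefficients.
\end{lem}

\begin{proof}
Choose a normal crossings compactification, with good reduction outside an integer $m$. By duality $H^\bullet_c(X)$ is of Tate type. Put
$$P(q)=\sum_{j,k}(-1)^j\dim\mathrm{gr}^W_{2k}H^j_c(X)\,q^k .$$
The weight spectral sequence computes the groups $\mathrm{gr}^W_wH^j_c(X)$ from the cohomology in degree $w$ of the smooth projective strata.

Let $p\nmid m$. The $p$-adic realization of $\mathrm{gr}^W_{2k}H^j_c(X)$ is crystalline at $p$, and its Hodge filtration has the single jump $k$. So the eigenvalues $\lambda$ of its crystalline Frobenius have $p$-adic valuation $k$. By \cite{KM}, applied to the strata, they are algebraic integers and Weil numbers of weight $2k$, and
$$|X(\F_{p^s})|=\sum_\lambda m_\lambda\lambda^s ,$$
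where $m_\lambda$ is the alternating multiplicity.

The $\lambda$ with $m_\lambda\ne0$ are permuted by $\mathrm{Gal}(\overline\Q/\Q)$, since the zeta function has rational coefficients. For such a $\lambda$, the number $\lambda/p^k$ is therefore an algebraic integer whose conjugates all have modulus one. So it is a root of unity. Its degree is bounded independently of $p$, and hence its order divides a fixed integer $e$. It follows that $|X(\F_{p^s})|=P(p^s)$ whenever $e$ divides $s$.

Fix a prime $\ell$, with cyclotomic character $\chi$. The continuous function
$$g\longmapsto\sum_j(-1)^j\,\mathrm{tr}\big(g\mid H^j_c(X_{\overline\Q},\Q_\ell)\big)-P(\chi(g)^{-1})$$
vanishes on $e$-th powers of geometric Frobenius elements, and so on all $e$-th powers, by Chebotarev's theorem. It factors through a compact $\ell$-adic Lie group, in which the $e$-th powers contain an open normal subgroup. Take for $F$ the fixed field of that subgroup.
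\end{proof}

\begin{proof}[Proof of theorem \ref{thmcrit}]
By proposition \ref{propcat}, (1) says that all $H_{\Gamma,k}$ are of Tate type. By proposition \ref{propminor}, the same then holds for every minor, and proposition \ref{propeuler} gives (3). Lemma \ref{lemcount} shows that (3) implies (2). If (2) holds, then only the Hodge types $(p,p)$ occur in $[X_\Gamma]$, by Katz's theorem and duality. Proposition \ref{propeuler} shows that the $H_{\Gamma,k}$ are of Tate type, which is (1).
\end{proof}

The equivalence of (2) and (3) did not use $(*)$. Thus, for arbitrary graphs, potential polynomiality of $N_\Gamma$ is inherited by minors.

\subsection{Ramification}

\begin{prop}\label{propram}
Let $\Gamma$ be primitive divergent and let $p\neq\ell$. If $X_\Gamma$ has the same Euler characteristic over $\overline\F_p$ as over $\C$, then the $\ell$-adic realizations of the $H_k$ are unramified at $p$.
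\end{prop}

\begin{proof}
The variety $X_\Gamma$ and the sheaves $\cL_k$ extend smoothly over $\Z_p$. Write $X_s$ and $X_\eta$ for the geometric special and generic fibres. We work $\ell$-adically, and tensor all cohomology groups with the fraction field of $R_\ell$.

We claim that $H^j_c(X_s,\cL)\to H^j(X_s,\cL)$ is injective. By \cite{dJ} there is an alteration $\widetilde X\to X_s$, where $\widetilde X$ is smooth and has a normal crossings compactification. Pull-back to $\widetilde X$ is injective on cohomology with compact supports, by the trace map. Since $\widetilde X$ is proper over $\G_m^{n+1}$, the linear forms $\delta_i$ of its boundary components are non-zero. As $\cL$ is tame, the Koszul argument of \S\ref{secttwist} shows that forgetting supports is an isomorphism on $\widetilde X$. The claim follows.

By Artin vanishing and duality, $H^j_c(X_s,\cL)$ therefore vanishes for $j\neq n$. Its dimension for $j=n$ is $(-1)^n$ times the Euler characteristic of $X_s$, because $\cL/\p\cL$ is the constant sheaf. The same holds on $X_\eta$.

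The claim also shows that the cup product of $H^n_c(X_s,\cL)$ with $H^n_c(X_s,\cL')$ has no left kernel. Specialization preserves cup products and traces. Hence
$$H^n_c(X_s,\cL)\longrightarrow H^n_c(X_\eta,\cL)$$
is injective, and by hypothesis it is bijective. Its image is fixed by inertia. So inertia acts trivially on $H_\ell$ tensored with the fraction field. Since $H$ is torsion-free, inertia acts trivially on $H_\ell$ and on its quotients.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmram}]
In case (1), theorem \ref{thmdict} shows that $[X_\Gamma]$ is a Laurent polynomial in $L$. Duality and the trace formula give a polynomial count at all primes of good reduction other than $\ell$.

In case (2), let $P$ be the polynomial. By Chebotarev's theorem only the $\Q_\ell(k)$ occur in $[X_\Gamma]$, and theorem \ref{thmdict} gives the first assertion. The Euler characteristic of $X_\Gamma$ equals $P(1)$ in every characteristic, so proposition \ref{propram} applies to all $p\neq\ell$. Objects unramified at $p$ form a stable subcategory, and proposition \ref{propcat} gives the second assertion.
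\end{proof}

\section{Proofs of the corollaries}

Let $g_\Gamma(q)$ be the number of points of $\F_q^{n+1}$ at which $U_\Gamma\neq0$. Sorting the points by their vanishing coordinates, and then inverting, gives
\begin{equation}\label{incl}
g_\Gamma(q)=(q-1)\sum_SN_{\Gamma/S}(q),\qquad(q-1)N_\Gamma(q)=\sum_S(-1)^{|S|}g_{\Gamma/S}(q).
\end{equation}
Here $\Gamma$ has at least one loop, and $S$ runs over the sets of edges which contain no cycle.

\begin{proof}[Proof of corollary \ref{corex}]
A primitive divergent graph with at most six loops has at most twelve edges. By \cite{St} and \eqref{incl}, $N_\Gamma(q)$ is a polynomial for all $q$. Theorems \ref{thmcrit} and \ref{thmram} apply.

For each of the two graphs of Brown and Schnetz, the affine graph hypersurface has $-a_p^2p^2$ points modulo $p^3$ over $\F_p$ \cite[\S1.3]{BS}. Here $a_p$ is the trace of Frobenius of an elliptic curve with complex multiplication by $\Q(\sqrt{-7})$.

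Suppose that all $I^\mm_a$ were of Tate type. By theorem \ref{thmcrit}\,(3), lemma \ref{lemcount} and \eqref{incl}, the count of the hypersurface would be given by a polynomial in $\Z[q]$ over some number field $F$. We may assume that $\sqrt{-7}\in F$. There would then be an integer $c$ such that $a_p^2\equiv c\pmod p$ for almost all $p$ lying below a prime of $F$ of degree one. So $a_p^2/p$ would lie within $|c|/p$ of an integer. But Hecke's equidistribution theorem shows that these numbers are dense in $[0,4]$.
\end{proof}

\begin{proof}[Proof of corollary \ref{corminor}]
Let $\cA$ be $\MT(\Z)$ or the category of objects of Tate type. Consider the simple graphs $\Gamma$ such that $H_{\Gamma,k}\in\cA$ for all $k$, together with the graphs without edges. This class is closed under minors, by proposition \ref{propminor}. It is therefore defined by finitely many forbidden minors \cite{RS2}.

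Primitive divergent graphs are simple, except for the one-loop graph, whose integral is a beta function. By proposition \ref{propcat}, such a graph lies in the class exactly when all $I^\mm_a$ lie in $\cP(\cA)$. The $I^\mm_a$ have weights $\geq0$ and are fixed by the real Frobenius. So for $\cA=\MT(\Z)$ this means that they lie in the span of the motivic multiple zeta values (\S\ref{sectmot}).

By corollary \ref{corex}, the class omits a planar graph. Hence it has bounded treewidth \cite{RS1} and can be recognized in linear time \cite{Bod}.
\end{proof}

\section{The wheel with three spokes}

We illustrate \eqref{euler} for the two-loop two-point function, for which $\Gamma=K_4$ and $n=5$. Put $t=q-1$ and $x_e=1/\alpha_e$. The condition $U_\Gamma\neq0$ becomes the invertibility of the reduced Laplacian with weights $x_e$. For each connected spanning subgraph we count the weights in $\F_q$, zero allowed, which make the Laplacian invertible:
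$$\begin{array}{l|c|l}
\text{subgraph}&\text{copies}&\text{count}\\\hline
K_4&1&q^2t^2(t^2+3t+3)\\
K_4\text{ minus an edge}&6&q^2t^2(t+2)\\
\text{square}&3&t^4+3t^3+t^2-t\\
\text{triangle with a pendant edge}&12&q^2t^2\\
\text{tree}&16&t^3
\end{array}$$
Inclusion--exclusion, followed by division by $t$, gives
$$N_\Gamma(q)=t^5-t^4+t^3-4t^2+6t-3 .$$
This is a polynomial, in agreement with \cite{BW} and theorem \ref{thmram}. By duality $[X_\Gamma]=L^5N_\Gamma(L^{-1})$. With $s=1-L^{-1}$, formula \eqref{euler} becomes
$$[H]=L^5\Big(\frac1s+\frac1{s^2}+\frac1{s^3}+\frac4{s^4}+\frac6{s^5}+\frac3{s^6}\Big).$$
All coefficients of this series are positive, as they must be. The top weight piece is $\Q(-5)^{16}$, with one copy for each spanning tree. The coefficient of $s^{-6}$ shows that $H$ has rank three, which is the number of master integrals for generic powers of the propagators.

\end{document}
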